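\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\setlist{itemsep=2pt,topsep=4pt}

\title{Central limit theorem for the Allen--Cahn equation with critical and supercritical random initial conditions at every coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $\partial_tu=\Delta u-\lambda u^3$ started from a stationary Gaussian field with short-range or power-law correlations. For every fixed $\lambda>0$ we prove a central limit theorem in the whole critical and supercritical range, and show that it fails outside this range. In the critical case, which includes mollified white noise in the plane, the coupling is not attenuated: the solution acquires a logarithmic correction, and its variance is asymptotic to $1/(6\lambda t\log t)$ whatever the mollifier. For short-range data in any dimension $d\ge2$, every odd Wiener chaos contributes to the limit, so that new noise is created at every coupling. For long-range data the limit is the heat flow of a fractional Gaussian field, and no noise is created. For short-range data in $d\ge3$, we also show that the effective variance is asymptotic to a multiple of $1/\lambda$ as $\lambda\to\infty$. The main estimate is a moment bound on the Feynman--Kac weights of the linearised equation, uniform in time and in the path.
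\end{abstract}

\section{Introduction}

This article concerns the behaviour on large scales of the solution of
\begin{equation}\label{eq:AC}
\partial_tu=\Delta u-\lambda u^3\quad\text{on }(0,\infty)\times\R^d,\qquad u(0,\cdot)=\rho*\xi,
\end{equation}
where $\lambda>0$ and $\xi$ is a white noise on $\R^d$. The kernel $\rho$ is smooth, non-negative, and of one of two types.
\begin{itemize}
\item[(S)] \emph{Short range:} $\rho$ has compact support and $\int\rho=1$. We then set $\alpha=d$.
\item[(L)] \emph{Long range:} $\nabla\rho\in L^2$, and $|x|^{(d+\alpha)/2}\rho(x)\to1$ as $|x|\to\infty$, for some $0<\alpha<d$. The initial covariance then decays like $|x|^{-\alpha}$.
\end{itemize}
Let $p_t$ be the heat kernel and $X(t)=p_t*u(0)$. The rescaling
\[
u_\eps(t,x)=\eps^{-\alpha/2}u(\eps^{-2}t,\eps^{-1}x),\qquad X_\eps(t,x)=\eps^{-\alpha/2}X(\eps^{-2}t,\eps^{-1}x)
\]
makes $X_\eps$ converge in law to $\bar h_t*\xi$, where $\bar h_t=p_t$ in case (S) and $\bar h_t=p_t*|\cdot|^{-(d+\alpha)/2}$ in case (L). It also turns $\lambda$ into $\lambda\eps^{\alpha-2}$. The problem is thus \emph{supercritical} for $\alpha>2$ and \emph{critical} for $\alpha=2$.

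The closest earlier work is that of Piernot and Ying \cite{PY}, who treat case (S) with $d\ge3$. They prove that $u_\eps$ converges in law to $\sigma_\lambda p_t*\tilde\xi$ for a white noise $\tilde\xi$, and that $\sigma_\lambda^2\lesssim\lambda^{-\theta}$ for each $\theta<1/2$. For small $\lambda$ they show that the correlation $c_\lambda$ between $\tilde\xi$ and $\xi$ is strictly below one, which they call \emph{creation of noise}. They expect this to hold for all $\lambda$, and they predict a fractional Gaussian limit in the supercritical long-range case.

The critical case has been studied for short-range data in the plane under weak coupling, that is, with $\lambda$ of order $1/\log\eps^{-1}$. Gabriel, Rosati and Zygouras \cite{GRZ} showed by a Wild expansion that $u_\eps$ is then close in $L^2(\PP)$ to a deterministic multiple of $X_\eps$, given by a McKean--Vlasov equation. Castillo and Dunlap \cite{CD} removed a smallness assumption and allowed more general non-linearities, using Malliavin calculus and the comparison principle. We know of no earlier limit theorem for the critical problem at fixed $\lambda$. For a critical theorem at fixed coupling in the different setting of driven diffusive systems, see \cite{CKM}.

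We prove the two predictions of \cite{PY} and solve the critical problem at fixed coupling. In contrast with the weak coupling regime, noise is created in the plane as well.

\subsection{Main results}

Set $\ell_\eps=1$ if $\alpha>2$ and $\ell_\eps=(\log\eps^{-1})^{1/2}$ if $\alpha=2$. Let $\Pi_n$ be the projection onto the $n$-th Wiener chaos of $\xi$.

\begin{theorem}\label{thm:main}
Let $\alpha\ge2$ and $\lambda>0$. There are $\sigma_\lambda\in(0,\infty)$ and $c_\lambda\in(0,1]$ such that, as $\eps\downarrow0$,
\[
(\ell_\eps u_\eps,\,X_\eps)\Longrightarrow(\sigma_\lambda\,\bar h_t*\tilde\xi,\ \bar h_t*\xi)_{t>0},
\]
where $\xi,\tilde\xi$ are jointly Gaussian standard white noises with $\E[\xi(x)\tilde\xi(y)]=c_\lambda\delta(x-y)$. The convergence in law holds for the locally uniform topology on $(0,\infty)\times\R^d$, and also in $C((0,\infty),\mathcal S'(\R^d))^2$. Moreover:
\begin{enumerate}[label=(\roman*)]
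\item\label{it:crit} If $\alpha=2$, then
\[
\E[u(t,0)^2]\sim\frac1{6\lambda\,t\log t}\quad(t\to\infty),\qquad\sigma_\lambda^2=\frac1{12\lambda\|\bar h_1\|_{L^2}^2}.
\]
In particular, $\sigma_\lambda^2=2\pi/(3\lambda)$ for short-range data in the plane.
\item\label{it:long} In case (L) we have $c_\lambda=1$, and $\ell_\eps u_\eps(t,x)-\sigma_\lambda X_\eps(t,x)\to0$ in $L^2(\PP)$.
\item\label{it:noise} In case (S) we have $c_\lambda<1$ for every $d\ge2$ and every $\lambda>0$. In fact, $\E[(\ell_\eps\Pi_nu_\eps(t,x))^2]$ has a strictly positive limit for every odd $n$.
\item\label{it:large} In case (S) with $d\ge3$, as $\lambda\to\infty$, the product $\lambda\sigma_\lambda^2$ converges to a limit in $(0,\infty)$ and $c_\lambda$ converges to a limit in $(0,1)$.
\end{enumerate}
\end{theorem}

The even chaoses vanish because $u$ is an odd function of $\xi$. The condition $\alpha\ge2$ cannot be relaxed. The next statement covers, in particular, short-range data on the line.

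\begin{proposition}\label{prop:sub}
If $\alpha<2$, there is no deterministic normalisation $b_\eps>0$ for which $b_\eps u_\eps$ converges in law to a non-zero Gaussian process in $C((0,\infty),\mathcal S'(\R^d))$.
\end{proposition}

We do not identify a limit in that regime. In the critical case our estimates are uniform for small $\lambda$, and they give the McKean--Vlasov approximation of \cite{GRZ,CD} for \eqref{eq:AC} with an error that is uniform in time.

\begin{proposition}\label{prop:weak}
Let $\alpha=2$ and $\bar m(t)=(1+6\lambda\int_0^t\E[X(s,0)^2]\dd s)^{-1/2}$. There is $C=C(d,\rho)$ such that, for all $\lambda\le1$, $t\ge0$ and $x\in\R^d$,
\[
\|u(t,x)-\bar m(t)X(t,x)\|_{L^2(\PP)}\le C\sqrt\lambda\,\|\bar m(t)X(t,x)\|_{L^2(\PP)}.
\]
\end{proposition}

Thus the relative error vanishes whenever $\lambda=\lambda_\eps\to0$, however slowly. By \ref{it:noise}, it does not vanish at any fixed $\lambda$ in case (S).

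\subsection{Notations and conventions}

We write $\|\cdot\|_p$ for the norm of $L^p(\PP)$, and $\HH=L^2(\R^d)$. The heat kernel is $p_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$, and $h_t=p_t*\rho$. The initial covariance is $\mathcal C(z)=\int\rho(z+y)\rho(y)\dd y$. Balls are denoted by $\BB(x,R)$. The process $B$ is a Brownian motion with generator $\Delta$, independent of $\xi$. We write $\mathbb E_{s,z}$ for the expectation over $B$ started from $z$ at time $s$, and $\mathbb E_{s,z}^{t,x}$ for that over the bridge to $(t,x)$. Constants, including those in $\lesssim$, may depend on $d$, $\rho$ and the exponent of the moment considered. Their dependence on $\lambda$ is specified in each section.

\section{Outline of the proof}

\subsection{The mechanism of convergence}

For a deterministic continuous path $\gamma$ and $0\le s\le t$, set
\[
A_{s,t}(\gamma)=3\lambda\int_s^tu(r,\gamma_r)^2\dd r,\qquad m(t)=e^{-\E A_{0,t}},\qquad W_{s,t}(\gamma)=e^{-(A_{s,t}(\gamma)-\E A_{s,t})}.
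\]
By stationarity, $\E A_{s,t}$ does not depend on $\gamma$. The fundamental solution of the linearised operator $\partial_t-\Delta+3\lambda u^2$ is
\begin{equation}\label{eq:G}
G(t,x;s,z)=p_{t-s}(x-z)\,\mathbb E_{s,z}^{t,x}\big[e^{-A_{s,t}(B)}\big]=\frac{m(t)}{m(s)}\,p_{t-s}(x-z)\,\mathbb E_{s,z}^{t,x}\big[W_{s,t}(B)\big],
\end{equation}
and the Malliavin derivative of the solution is
\begin{equation}\label{eq:Du}
D_yu(t,x)=\int G(t,x;0,z)\rho(z-y)\dd z.
\end{equation}

Here is the heuristic picture. Each unit of $\log t$ contributes to $A$ a term whose mean and fluctuations are both of the order of $g=3\lambda t\,\E[u(t,0)^2]$. For $\alpha>2$ these terms are summable. For $\alpha=2$ one expects $g$ to be proportional to $m^2$, so that $\mathrm dg/\mathrm d\log t\approx-2g^2$ and $g\approx1/(2\log t)$. The means are then not summable, which causes the logarithmic correction. The variances are summable, so $W_{0,t}$ should converge. Its limit is decided at the beginning of the path, and $D_yu(t,x)$ should therefore factorise as $m(t)h_t(x-y)Z(y)$ for a stationary field $Z$.

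\subsection{Main tools}

The following two statements make this picture precise.

\begin{proposition}\label{prop:W}
Let $\alpha\ge2$, $p\ge2$ and $\lambda\le\Lambda$. With constants depending on $\Lambda$ but not on $\lambda$, we have, for all $\gamma$ and $0\le s\le t$,
\[
\|W_{s,t}(\gamma)\|_p\lesssim1,\qquad\|W_{s,t}(\gamma)-1\|_p\lesssim\omega(s):=\Big(\frac{\lambda}{1+\lambda\log(1+s)}\Big)^{1/2}.
\]
\end{proposition}

\begin{proposition}\label{prop:Z}
Let $\alpha\ge2$. There is a stationary field $Z$, a square integrable function of $\xi$ with $\E Z(0)\ge1$, such that
\[
\E\big\|m(t)^{-1}Du(t,x)-h_t(x-\cdot)Z\big\|_\HH^2=o\big(\|h_t\|_\HH^2\big)\qquad(t\to\infty).
\]
In case (L), $Z$ is a deterministic constant. In case (S), $Z(y)$ is the limit in $L^2(\PP)$ of $Z_t(y)=m(t)^{-1}\int D_yu(t,x)\dd x$.
\end{proposition}

The difficulty lies in Proposition \ref{prop:W} for $\alpha=2$, where no parameter is small at the outset. We first show that $g$ decays like a small power of $\log t$. We then decouple the scales along an arbitrary path. Because $A$ is non-negative, this bounds all moments of $W$ in terms of the fourth moment of $u$ alone, and the estimate closes.

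The central limit theorem follows from Proposition \ref{prop:Z} by the integration by parts method of Nourdin and Peccati \cite{NP}. The pointwise bound on $Du$ comes from \cite{CD}, and the lower bound on the first chaos by Jensen's inequality comes from \cite{PY}. Malliavin calculus has been used for related limit theorems for stochastic heat equations, see \cite{GL} and, for long-range noise, \cite{GHL}.

\subsection{The variance and the correlations}

The chaos of order $2k+1$ survives exactly when $\Pi_{2k}Z\ne0$. To prove this, we differentiate $u$ in $2k+1$ directions supported far from one another. These perturbations meet only at late times, when the effective coupling is small for any $\lambda$. The leading term is then a sum over ternary trees, all of the same sign.

As $\lambda\to\infty$, the bound on $Du$ ceases to be useful. We replace it by a deterministic bound on the influence of one unit cube of noise on $\sqrt\lambda u$, which holds uniformly in $\lambda$.

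\section{Preliminaries}

In this section constants may depend on an upper bound $\Lambda$ for $\lambda$, except in the proof of Proposition \ref{prop:Z}, where $\lambda$ is fixed.

\subsection{The Malliavin calculus setting}

The field $\rho*\xi$ has a continuous version of at most polynomial growth. For continuous data of at most exponential growth, \eqref{eq:AC} has a unique classical solution. This solution is differentiable in the data, and its derivative solves the linearised equation \cite[Appendix B]{PY}. Since $f\mapsto\rho*f$ maps $\HH$ continuously into the bounded continuous functions, the chain rule and the Feynman--Kac formula give \eqref{eq:Du} in both cases (S) and (L). We write $D_f=\langle D\,\cdot\,,f\rangle_\HH$ for $f\in\HH$.

We use the following standard facts \cite{Nu,NP}. Let $F\in\mathbb D^{1,2}$, and set $\RR=\sum_{n\ge0}(n+1)^{-1}\Pi_n$.
\begin{enumerate}[label=(G\arabic*)]
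\item\label{G1} For $p\ge2$, $\|F-\E F\|_p\lesssim\big\|\|DF\|_\HH\big\|_p\le(\int\|D_yF\|_p^2\dd y)^{1/2}$.
\item\label{G2} Let $\mathcal F_E$ be generated by the noise in a set $E\subset\R^d$. If $\|\one_{E^c}DF\|_\HH\le b$ almost surely, then $\E e^{q(F-\E[F|\mathcal F_E])}\le e^{q^2b^2/2}$ for all $q\in\R$. This is Gaussian concentration, applied conditionally on $\mathcal F_E$.
\item\label{G3} For $n\ge1$, $\|\Pi_nF\|_2^2=n^{-1}\E\|\Pi_{n-1}DF\|_\HH^2$. If $\E F=0$ and $\varphi\in C^1_b$, then $\E[F\varphi(F)]=\E[\varphi'(F)\langle DF,\RR DF\rangle_\HH]$.
\item\label{G4} The translations of white noise are mixing, hence ergodic.
\end{enumerate}

\subsection{First estimates on the solution}

In both cases, direct computation gives
\begin{equation}\label{eq:h}
h_t(x)\lesssim(1+\sqrt t+|x|)^{-\frac{d+\alpha}2},\qquad h_t(x)\gtrsim t^{-\frac{d+\alpha}4}\quad\text{for }t\ge1,\ |x|\le\sqrt t.
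\end{equation}
Hence $\|h_t\|_\HH^2\asymp(1+t)^{-\alpha/2}$ and, by Plancherel's identity,
\begin{equation}\label{eq:hh}
\langle h_r(a-\cdot),h_{r'}(b-\cdot)\rangle_\HH=(p_{r+r'}*\mathcal C)(a-b)\lesssim(1+r+r')^{-\alpha/2}.
\end{equation}
By dominated convergence, $\eps^{-(d+\alpha)/2}h_{t/\eps^2}(\cdot/\eps)\to\bar h_t$ in $\HH$.

The field $u$ is stationary and symmetric in law, so it is centred. Formula \eqref{eq:Du} and Lemma \ref{lem:det}(a) give the almost sure bounds
\begin{equation}\label{eq:det}
0\le D_yu(t,x)\le h_t(x-y),\qquad|u(t,x)|\le(2\lambda t)^{-1/2}.
\end{equation}
In particular $\|u(t,x)\|_p\lesssim\|h_t\|_\HH$. Keeping the weight in \eqref{eq:G}, and writing $w_p(t)=\sup_\gamma\|W_{0,t}(\gamma)\|_p$, we get from Minkowski's inequality and \ref{G1}
\begin{equation}\label{eq:upper}
\|D_yu(t,x)\|_p\le w_p(t)m(t)h_t(x-y),\qquad\|u(t,x)\|_p\lesssim w_p(t)m(t)\|h_t\|_\HH.
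\end{equation}

Let $k_t(x)=\E G(t,x;0,0)$. Jensen's inequality gives $\E W\ge1$, so $m(t)p_t\le k_t\le p_t$. Projecting onto the first chaos, we obtain
\begin{equation}\label{eq:lower}
\E[u(t,0)^2]\ge\|k_t*\rho\|_\HH^2\ge m(t)^2\|h_t\|_\HH^2.
\end{equation}
The definition of $m$ then yields
\begin{equation}\label{eq:ode}
\frac{\mathrm d}{\mathrm dt}m(t)^{-2}=6\lambda\,\frac{\E[u(t,0)^2]}{m(t)^2}\ge6\lambda\|h_t\|_\HH^2.
\end{equation}
For $\alpha=2$ this implies
\begin{equation}\label{eq:m}
m(t)^2\lesssim(1+\lambda\log(1+t))^{-1}.
\end{equation}
Finally, set
\[
S_t(x)=\int G(t,x;0,z)\dd z\in[0,1],\qquad\mu(t)=\E S_t(0)=\int k_t.
\]
Since $G$ is bounded by the heat kernel, $S_t\le p_{t-s}*S_s$ for $s\le t$. In particular, $\mu$ is non-increasing.

\subsection{Moments of the Feynman--Kac weights}

We now prove Proposition \ref{prop:W}. Set
\[
Q_t=3\lambda t\,u(t,0)^2\in[0,\tfrac32],\qquad\tau(t)=\log(e+t).
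\]
The first lemma shows that the critical problem becomes weakly coupled at late times.

\begin{lemma}\label{lem:apriori}
If $\alpha=2$, then $\|Q_t\|_p\lesssim\tau(t)^{-1/7}$ for every $p\ge2$.
\end{lemma}

\begin{proof}
\emph{Step 1: decay of $\mu$.} Let $t\ge1$ and $R^2=4dt/\mu(t)$. The mass of $p_t$ outside $\BB(0,R)$ is at most $2dt/R^2=\mu(t)/2$. So $k_t$ has mass at least $\mu(t)/2$ in this ball, and by \eqref{eq:h} we have $k_t*h_{4R^2}\gtrsim\mu(t)R^{-(d+2)/2}$ there. By \eqref{eq:lower} and Young's inequality,
\[
\E[u(t,0)^2]\ge\|k_t*h_{4R^2}\|_\HH^2\gtrsim\mu(t)^2R^{-2}\asymp\mu(t)^3/t.
\]
As $\mu$ is non-increasing, it follows that $\E A_{0,t}\gtrsim\lambda\mu(t)^3\log t$.

On the other hand, \eqref{eq:det} gives
\begin{equation}\label{eq:DA}
|D_yA_{0,t}(\gamma)|\lesssim\sqrt\lambda\int_0^tr^{-1/2}h_r(\gamma_r-y)\dd r.
\end{equation}
By \ref{G1} and \eqref{eq:hh}, for $t\ge2$ and every path,
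\[
\Var A_{0,t}(\gamma)\lesssim\lambda\int_0^t\!\!\int_0^t\frac{\dd r\dd r'}{\sqrt{rr'}\,(1+r+r')}\lesssim\lambda\log t.
\]
Now $\mu(t)$ is an average over paths of $\E e^{-A_{0,t}(\gamma)}$. Chebyshev's inequality therefore gives
\[
\mu(t)\le e^{-\E A_{0,t}/2}+\frac{4\sup_\gamma\Var A_{0,t}(\gamma)}{(\E A_{0,t})^2}\lesssim\frac1{\mu(t)^6\lambda\log t}.
\]
Hence $\mu(t)\lesssim(\lambda\log t)^{-1/7}$, and $\lambda\mu(t)\lesssim\tau(t)^{-1/7}$ for all $t$.

\emph{Step 2: higher moments.} By \eqref{eq:Du} and \eqref{eq:hh},
\[
\|Du(t,0)\|_\HH^2=\iint G(t,0;0,z)G(t,0;0,z')\,\mathcal C(z-z')\dd z\dd z'\lesssim\frac{S_t(0)}{1+t}.
\]
Thus \ref{G1}, with exponent $2p$, gives $\|Q_t\|_p\lesssim\lambda\|S_t(0)\|_p$.

The variable $S_s(x)$ is the average of $e^{-A_{0,s}(\gamma)}$ over the paths $\gamma_r=x+B_{s-r}$, with $B_0=0$. Averaging \eqref{eq:DA} gives $|D_yS_s(x)|\lesssim\sqrt{\lambda s}\,h_s(x-y)$. Consequently, $p_{t-s}*S_s(0)$ has mean $\mu(s)$, and its derivative has norm at most $C\sqrt{\lambda s}\,\|h_t\|_\HH$. For $t\ge1$ take $s=\sqrt t$. By \ref{G1},
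\[
\|S_t(0)\|_p\le\|p_{t-s}*S_s(0)\|_p\le\mu(\sqrt t)+Ct^{-1/4},
\]
and Step 1 concludes. For $t\le1$ the claim follows from $Q_t\le3/2$.
\end{proof}

The second lemma decouples the scales. It requires no regularity of the path.

\begin{lemma}\label{lem:decouple}
If $\alpha=2$, there is $C$ such that, for all $p\ge1$, all $\gamma$ and all $0\le s\le t$,
\[
\log\E[W_{s,t}(\gamma)^p]\le Cp^2\Big(1+\int_1^{t\vee1}\tau(r)^{1/28}\,\E[Q_r^2]\,\frac{\mathrm dr}r\Big).
\]
\end{lemma}

\begin{proof}
Since $A\ge0$ and $\E A_{0,1}\lesssim1$, we may assume $s\ge1$. For $a\ge1$ let $T(a)=a^{8a}$. Then
\[
T(1)=1,\qquad\frac{T(a+1)}{T(a)}\ge(a+1)^8,\qquad\frac{T'(a)}{T(a)}=8(1+\log a)\lesssim\tau(T(a))^{1/28}.
\]
For $\theta\in[0,1)$ and $j\ge1$, set $t_j=T(j+\theta)$, $n_j=8(1+\log(j+\theta))$, and
\[
a_j=3\lambda n_jt_j\,u(t_j,\gamma_{t_j})^2\,\one_{t_j\in[s,t]}.
\]
A change of variables gives $A_{s,t}(\gamma)=\int_0^1\sum_ja_j\dd\theta$. By H\"older's inequality in $\theta$,
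\begin{equation}\label{eq:holder}
\log\E[W_{s,t}(\gamma)^p]\le\int_0^1\log\E\exp\Big(-p\sum_j(a_j-\E a_j)\Big)\dd\theta.
\end{equation}

Fix $\theta$. Let $\BB_j=\BB(\gamma_{t_j},j^2\sqrt{t_j})$ and $E_j=\BB_j\setminus\bigcup_{i<j}\BB_i$. The sets $E_j$ are disjoint. Since $d\ge2$ and $t_j\ge j^8t_{j-1}$ for $j\ge2$, the upper bound in \eqref{eq:h} gives
\[
t_j\int_{E_j^c}h_{t_j}(\gamma_{t_j}-y)^2\dd y\lesssim j^{-4}+t_j^{-d/2}\sum_{i<j}i^{2d}t_i^{d/2}\lesssim j^{-4}.
\]
Together with \eqref{eq:det}, this shows that
\[
\|\one_{E_j^c}Da_j\|_\HH\le b_j:=C(1+\log j)\,j^{-2}.
\]
Put $b=\sum_jb_j<\infty$ and $\bar a_j=\E[a_j|\mathcal F_{E_j}]$. H\"older's inequality with exponents $b/b_j$ and \ref{G2} yield
\[
\E\exp\Big(-2p\sum_j(a_j-\bar a_j)\Big)\le e^{2p^2b^2}.
\]
The variables $\bar a_j$ are independent and non-negative. Using $e^{-x}\le1-x+x^2/2$ for $x\ge0$, and $\E\bar a_j^2\le\E a_j^2$, we get
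\[
\E\exp\Big(-2p\sum_j(\bar a_j-\E a_j)\Big)\le\exp\Big(2p^2\sum_j\E a_j^2\Big).
\]
By the Cauchy--Schwarz inequality, the integrand in \eqref{eq:holder} is at most $p^2(b^2+\sum_j\E a_j^2)$. Finally, $\E a_j^2=n_j^2\E[Q_{t_j}^2]\one_{t_j\in[s,t]}$ and $n_j\dd\theta=\mathrm dt_j/t_j$, so integrating in $\theta$ gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:W}]
We will use the elementary bound
\begin{equation}\label{eq:elem}
|W_{s,t}-1|\le(1+W_{s,t})\,|A_{s,t}-\E A_{s,t}|.
\end{equation}
If $\alpha>2$, then $\|A_{s,t}\|_{2p}\lesssim\lambda\int_s^t\|h_r\|_\HH^2\dd r\lesssim\lambda(1+s)^{1-\alpha/2}\lesssim\omega(s)$, and $W_{s,t}\le e^{\E A_{s,t}}\lesssim1$. Both claims follow.

Let $\alpha=2$. Lemma \ref{lem:apriori} with $p=28$ gives $\PP(Q_r>\tau(r)^{-1/14})\lesssim\tau(r)^{-2}$. As $Q_r\le3/2$, it follows that
\[
\tau(r)^{1/28}\E[Q_r^2]\le\tau(r)^{-1/28}\E Q_r+C\tau(r)^{-3/2}.
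\]
Recall that $\int_0^t\E Q_r\dd r/r=\log(1/m(t))$. Hence, for each $\delta>0$, the integral in Lemma \ref{lem:decouple} is at most $\delta\log(1/m(t))+C_\delta$. Choosing $\delta$ small, we obtain $w_4(t)^4\lesssim1/m(t)$. Then \eqref{eq:upper} and \eqref{eq:m} give
\[
\E[Q_t^2]\lesssim\lambda^2m(t)^3\lesssim\tau(t)^{-3/2}\qquad(t\ge1).
\]
The integral in Lemma \ref{lem:decouple} is therefore bounded uniformly in $t$. This proves the first claim for every $p$.

With this bound, \eqref{eq:upper} gives
\[
\|D_yA_{s,t}(\gamma)\|_p\lesssim\lambda\int_s^t\frac{m(r)^2}{\sqrt{1+r}}\,h_r(\gamma_r-y)\dd r.
\]
We apply \ref{G1}, then \eqref{eq:hh}, then Hilbert's inequality $\iint_{\R_+^2}\frac{f(r)f(r')}{r+r'}\le\pi\int_{\R_+}f^2$, and finally \eqref{eq:m}:
\[
\|A_{s,t}-\E A_{s,t}\|_p^2\lesssim\lambda^2\int_s^\infty\frac{m(r)^4}{1+r}\dd r\lesssim\omega(s)^2.
\]
The second claim follows from \eqref{eq:elem} and the Cauchy--Schwarz inequality.
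\end{proof}

\subsection{Factorisation of the Malliavin derivative}

\begin{proof}[Proof of Proposition \ref{prop:Z}]
Since $W_{0,t}=W_{0,s}W_{s,t}$, Proposition \ref{prop:W} gives $\|W_{0,t}(\gamma)-W_{0,s}(\gamma)\|_2\lesssim\omega(s)$. Hence $\zeta_s(z)=\mathbb E_{0,z}[W_{0,s}(B)]$ converges in $L^2(\PP)$ to a stationary field $\zeta(z)$, with $\|\zeta(z)-\zeta_s(z)\|_2\lesssim\omega(s)$ and $\E\zeta(z)\ge1$.

By the Markov property,
\[
p_t(x-z)\,\mathbb E_{0,z}^{t,x}[W_{0,s}(B)]=\mathbb E_{0,z}[W_{0,s}(B)\,p_{t-s}(x-B_s)].
\]
So \eqref{eq:G} gives
\[
\big\|m(t)^{-1}G(t,x;0,z)-p_t(x-z)\zeta(z)\big\|_2\lesssim\omega(s)p_t(x-z)+\mathbb E_{0,z}|p_{t-s}(x-B_s)-p_t(x-z)|.
\]
The last term is at most $2p_t(x-z)$. For $t\ge2s+1$, it is also at most $C_st^{-(d+1)/2}$, by the mean value theorem. Taking the geometric mean bounds it by $C_st^{-1/4}p_{2t}(x-z)$. We integrate against $\rho(z-y)$, let $t\to\infty$, and then let $s\to\infty$. This shows that, up to an error $o(\|h_t\|_\HH)$ in $L^2(\PP;\HH)$, the function $m(t)^{-1}Du(t,x)$ equals
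\[
\Psi(y)=\int\rho(z-y)p_t(x-z)\zeta(z)\dd z.
\]

In case (S), set $Z(y)=\int\rho(z-y)\zeta(z)\dd z$. The same formula with $\zeta_t$ in place of $\zeta$ gives $Z_t(y)$, so $Z_t(y)\to Z(y)$. For $t\ge1$ and $z-y$ in the support of $\rho$, we have $|p_t(x-z)-h_t(x-y)|\lesssim t^{-1/2}p_{2t}(x-y)$. Thus $\E\|\Psi-h_t(x-\cdot)Z\|_\HH^2\lesssim t^{-1}\|h_t\|_\HH^2$.

In case (L), set $Z=\E\zeta(0)$. For any $R$,
\begin{align*}
\E\|\Psi-h_t(x-\cdot)Z\|_\HH^2&=\int p_{2t}(z)\,\mathcal C(z)\Cov(\zeta(z),\zeta(0))\dd z\\
&\le C_Rt^{-d/2}+\|h_t\|_\HH^2\sup_{|z|\ge R}|\Cov(\zeta(z),\zeta(0))|.
\end{align*}
We conclude using $\alpha<d$ and \ref{G4}.
\end{proof}

\section{Proof of the main results}

In Sections \ref{sec:conv} and \ref{sec:noise}, $\lambda$ is fixed and constants may depend on it.

\subsection{Proof of the convergence}\label{sec:conv}

We begin with the variance. Set
\[
\kappa^2=\E[Z(0)\RR Z(0)]=\sum_{n\ge0}\frac{\|\Pi_nZ(0)\|_2^2}{n+1}\ge1.
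\]
Proposition \ref{prop:Z} and \ref{G3} give, as $t\to\infty$,
\begin{equation}\label{eq:var}
\frac{\E[u(t,0)^2]}{m(t)^2\|h_t\|_\HH^2}\to\kappa^2,\qquad\frac{\|\Pi_nu(t,0)\|_2^2}{m(t)^2\|h_t\|_\HH^2}\to\frac{\|\Pi_{n-1}Z(0)\|_2^2}n.
\end{equation}
If $\alpha>2$, then $m(t)$ decreases to a positive limit. If $\alpha=2$, then $\|h_t\|_\HH^2\sim\|\bar h_1\|_\HH^2/t$, and \eqref{eq:ode} and \eqref{eq:var} give
\begin{equation}\label{eq:masymp}
m(t)^{-2}\sim6\lambda\kappa^2\|\bar h_1\|_\HH^2\log t.
\end{equation}
In both cases $\ell_\eps m(\eps^{-2}t)$ converges to a constant $m_*>0$, locally uniformly in $t>0$. We define
\begin{equation}\label{eq:constants}
\sigma_\lambda=m_*\kappa,\qquad c_\lambda=\E Z(0)/\kappa\in(0,1].
\end{equation}

Item \ref{it:crit} follows from \eqref{eq:var} and \eqref{eq:masymp}, in which $\kappa$ cancels; recall that $\|p_1\|_\HH^2=1/(8\pi)$ in the plane. In case (L) we have $Z=\kappa$, so $c_\lambda=1$. Since $DX(t,x)=h_t(x-\cdot)$, Proposition \ref{prop:Z} and \ref{G1} show that $\|u(t,x)-\kappa m(t)X(t,x)\|_2=o(m(t)\|h_t\|_\HH)$. This is item \ref{it:long}.

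\paragraph{Finite-dimensional distributions.}
Consider a finite linear combination
\[
F_\eps=\sum_i\big(a_i\ell_\eps u_\eps(t_i,x_i)+b_iX_\eps(t_i,x_i)\big),
\]
and put $f=\sum_ia_i\bar h_{t_i}(x_i-\cdot)$ and $g=\sum_ib_i\bar h_{t_i}(x_i-\cdot)$. By Proposition \ref{prop:Z} and the convergence of the rescaled kernels,
\[
D_yF_\eps=\eps^{d/2}\big(m_*f(\eps y)Z(y)+g(\eps y)\big)+o(1)\quad\text{in }L^2(\PP;\HH).
\]
As $\RR$ is a contraction, $\Gamma_\eps=\langle DF_\eps,\RR DF_\eps\rangle_\HH$ equals
\[
\int\Big(m_*^2f(y)^2\,(Z\,\RR Z)(y/\eps)+m_*f(y)g(y)\,(Z+\RR Z)(y/\eps)+g(y)^2\Big)\dd y
\]
up to an error that vanishes in $L^1(\PP)$. By the mean ergodic theorem, $\Gamma_\eps$ converges in $L^1(\PP)$ to
\[
\varsigma^2=\sigma_\lambda^2\|f\|_\HH^2+2\sigma_\lambda c_\lambda\langle f,g\rangle_\HH+\|g\|_\HH^2,
\]
which is the variance of $\sigma_\lambda\tilde\xi(f)+\xi(g)$. By \ref{G3}, the characteristic function $\chi_\eps$ of $F_\eps$ satisfies
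\[
\chi_\eps'(\theta)=-\theta\,\E[\Gamma_\eps e^{i\theta F_\eps}]=-\theta\varsigma^2\chi_\eps(\theta)+o(1),
\]
locally uniformly in $\theta$. Hence $\chi_\eps(\theta)\to e^{-\varsigma^2\theta^2/2}$.

\paragraph{Tightness.}
By \eqref{eq:det}, the field $U=\ell_\eps u_\eps$ solves $\partial_tU=\Delta U-VU$ with $0\le V\le1/(2t)$. By \eqref{eq:upper} and Proposition \ref{prop:W}, $\|U(t,x)\|_p$ is bounded uniformly in $x$ and small $\eps$, and locally uniformly in $t>0$. Fix $p>d+2$. The interior $W^{2,1}_p$ estimate \cite[Chapter VII]{Li} and the Sobolev embedding bound a H\"older norm of $U$ on a compact cylinder by its $L^p$ norm on a larger one, with a deterministic constant.

Thus, for $0<a<b$, the expected H\"older norm of $U$ on the product of $[a,b]$ and a unit cube is bounded uniformly in $\eps$ and in the cube. This gives tightness for the norm $\sup_{t\in[a,b],\,x}(1+|x|)^{-d-2}|U(t,x)|$. The same argument applies to $X_\eps$. Convergence in both stated topologies follows.\qed

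\subsection{Proof of the creation of noise}\label{sec:noise}

In view of \eqref{eq:var} and \eqref{eq:constants}, item \ref{it:noise} follows from the next lemma.

\begin{lemma}
In case (S) with $d\ge2$, we have $\Pi_{2k}Z(0)\ne0$ for every $k\ge1$.
\end{lemma}

\begin{proof}
\emph{Step 1: higher derivatives.} Fix $k$; constants may depend on it. Let $L\ge1$ be so large that $\rho$ is supported in $\BB(0,L/2)$. For $i\in I_*=\{0,\dots,2k\}$ set
\[
z_i=4iLe_1,\qquad f_i=\one_{\BB(z_i,L)},\qquad\phi_i(t)=h_t*f_i,\qquad\phi=\sum_i\phi_i.
\]
We have $\one_{\BB(z_i,L/2)}\le\phi_i(0)\le\one_{\BB(z_i,3L/2)}$, and the larger balls are at mutual distance at least $L$. Writing $\hat t=t/L^2$, we deduce that, for $i\ne j$ and every $N$,
\begin{equation}\label{eq:phi}
\phi\lesssim(1+\hat t)^{-d/2},\qquad\min(\phi_i,\phi_j)\lesssim_N(\hat t\wedge1)^N(1+\hat t)^{-d/2}.
\end{equation}

For non-empty $I\subset I_*$, let $U_I=m^{-1}(\prod_{i\in I}D_{f_i})u$. Define
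\[
\mathcal G[F](t,x)=\int_0^t\!\!\int p_{t-s}(x-z)\,\mathbb E_{s,z}^{t,x}[W_{s,t}(B)]\,F(s,z)\dd z\dd s.
\]
Differentiating \eqref{eq:AC} and using \eqref{eq:G}, we find for $|I|\ge2$
\begin{equation}\label{eq:U}
U_I=-6\lambda\,\mathcal G\Big[m\,u\sum_{\{J,K\}}U_JU_K+m^2\sum_{\{J,K,M\}}U_JU_KU_M\Big].
\end{equation}
The sums run over the partitions of $I$ into two and three non-empty blocks. The differentiations are justified inductively: by \eqref{eq:det}, all the derivatives and the corresponding difference quotients are bounded by a deterministic multiple of $\phi$ on bounded time intervals.

Set $T_{\{i\}}=U_{\{i\}}$, and define $T_I$ for $|I|\ge2$ by the recursion \eqref{eq:U} with the first sum omitted.

\emph{Step 2: the ternary trees dominate.} Put
\[
\beta=L\,m(L^2),\qquad\delta=L^{1-d/2}m(L^2)\le1.
\]
Then $\delta\to0$ as $L\to\infty$, by \eqref{eq:m} when $d=2$. Write $F=\mathcal O(a)$ if, for all $p$ and $N$,
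\[
\|F(t,x)\|_p\lesssim_{p,N}a\,(\hat t\wedge1)^N\phi(t,x)\quad\text{uniformly in }L,t,x.
\]
We claim that, for $|I|\ge2$,
\begin{equation}\label{eq:claim}
U_I=\mathcal O(\beta^{|I|-1}),\qquad T_I=\mathcal O(\beta^{|I|-1}),\qquad U_I-T_I=\mathcal O(\delta\beta^{|I|-1}).
\end{equation}

We argue by induction on $|I|$, starting from $\|U_{\{i\}}\|_p\lesssim\phi_i$, which follows from \eqref{eq:upper}. Consider a product of $q\in\{2,3\}$ factors $U_J$ or $T_J$ indexed by a partition of $I$. By \eqref{eq:phi}, the induction hypothesis and H\"older's inequality, its $L^p(\PP)$ norm at time $s$ is at most
\[
C\beta^{|I|-q}(\hat s\wedge1)^N(1+\hat s)^{-(q-1)d/2}\phi.
\]
If one factor is replaced by $U_J-T_J$, this bound gains a factor $\delta$.

Since $3\lambda u^2\le3/(2s)$, we have $m(s)\le m(L^2)(\hat s\wedge1)^{-3/2}$. Also $\|u(s,z)\|_p\lesssim m(s)s^{-d/4}$. Negative powers of $\hat s\wedge1$ are absorbed by increasing $N$. The two terms in the bracket of \eqref{eq:U} therefore have norms at most constant multiples of
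\[
L^{-2}\delta\beta^{|I|-1}(\hat s\wedge1)^N(1+\hat s)^{-3d/4}\phi\qquad\text{and}\qquad L^{-2}\beta^{|I|-1}(\hat s\wedge1)^N(1+\hat s)^{-d}\phi.
\]
By Proposition \ref{prop:W}, $\|\mathcal G[F](t)\|_p\lesssim\int_0^tp_{t-s}*\|F(s)\|_{2p}\dd s$. Moreover $p_{t-s}*\phi(s)=\phi(t)$ and $3d/4>1$. Integrating in $s$ proves \eqref{eq:claim}.

\emph{Step 3: lower bound.} The field $T_I$ vanishes for even $|I|$. For $|I|=2j+1$, unfolding the recursion writes $(-1)^jT_I$ as an integral, against a positive deterministic measure, of products of weights $W$. Each such product is the exponential of a centred variable, so its mean is at least one.

We restrict all branching times to $[0,L^2]$, where $m\ge m(L^2)$, and obtain $(-1)^j\E T_I\ge\bar T_I$. Here
\[
\bar T_{\{i\}}(t)=p_t*\one_{\BB(z_i,L/2)},\qquad\bar T_I(t)=6\lambda m(L^2)^2\int_0^{t\wedge L^2}p_{t-s}*\sum_{\{J,K,M\}}\bar T_J\bar T_K\bar T_M(s)\dd s.
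\]
By scaling, $\int\bar T_{I_*}(t,x)\dd x=c\,\beta^{2k}L^d$ for $t\ge L^2$, with $c>0$ independent of $L$. Since $\int\phi(t,x)\dd x\lesssim L^d$, \eqref{eq:claim} allows us to fix $L$ so large that
\[
(-1)^k\int\E U_{I_*}(t,x)\dd x\ge\tfrac c2\,\beta^{2k}L^d\qquad\text{for all }t\ge L^2.
\]

The $f_i$ are orthogonal. Gaussian integration by parts therefore identifies this integral with $\E[\langle Z_t,f_0\rangle\,\xi(f_1)\cdots\xi(f_{2k})]$. Letting $t\to\infty$, we see that $\langle Z,f_0\rangle$ is not orthogonal to $\xi(f_1)\cdots\xi(f_{2k})$, which lies in the chaos of order $2k$. Stationarity gives the claim.
\end{proof}

\subsection{Proof of the large coupling asymptotics}

We prove item \ref{it:large}. Assume (S), $d\ge3$ and $\lambda\ge1$. Constants in this subsection do not depend on $\lambda$.

The field $v=\sqrt\lambda\,u$ solves $\partial_tv=\Delta v-v^3$ with data $\sqrt\lambda\,\rho*\xi$. Let $\square_k=k+[0,1)^d$ for $k\in\mathbb Z^d$. By Lemma \ref{lem:det}(c), any modification of the noise within $\square_k$ changes $v(t,x)$, for $t\ge1$, by at most
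\begin{equation}\label{eq:infl}
g_t(x-k),\qquad\text{where }g_t=Cp_{t_0t}.
\end{equation}

\paragraph{Step 1: reduction to a finite time.}
Reveal the noise one cube at a time. The increments of the Doob martingale of $v(t,x)$ are bounded by \eqref{eq:infl}. Their orthogonality and Azuma's inequality give, for $t\ge1$,
\begin{equation}\label{eq:mart}
\|v(t,x)\|_4\lesssim t^{-d/4},\qquad|\E[v(t,0)v(t,x)]|\le\sum_kg_t(k)g_t(x-k).
\end{equation}
Resampling the noise in $\square_k$ also shows that $|\E[v(t,0)\xi(\one_{\square_k})]|\le g_t(k)$.

Let $1\le r\le t$. Since $|a^3-b^3|\le\frac32(a^2+b^2)|a-b|$, resampling the noise in $\square_k$ changes the centred variable $p_{t-r}*v(r)^3(0)$ by at most $Cr^{-d/2}g_t(k)$ in $L^2(\PP)$. The Efron--Stein inequality \cite[Theorem 3.1]{BLM} and Duhamel's formula then give
\begin{equation}\label{eq:duh}
\|v(t,0)-p_{t-s}*v(s)(0)\|_2\lesssim t^{-d/4}s^{1-d/2},\qquad1\le s\le t.
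\end{equation}

Set $\Sigma_\lambda(s)^2=\int\E[v(s,0)v(s,x)]\dd x$. As $t\to\infty$, after division by $\|p_t\|_\HH$, the $L^2(\PP)$ norms of the two terms in \eqref{eq:duh} converge to $\sqrt\lambda\sigma_\lambda$ and $\Sigma_\lambda(s)$. The norms of their first chaos projections converge to $\sqrt\lambda\sigma_\lambda c_\lambda$ and $\sqrt\lambda\mu(s)$. Here we used \eqref{eq:var} and \eqref{eq:constants}. Hence
\begin{equation}\label{eq:unif}
|\sqrt\lambda\sigma_\lambda-\Sigma_\lambda(s)|+|\sqrt\lambda\sigma_\lambda c_\lambda-\sqrt\lambda\mu(s)|\lesssim s^{1-d/2}.
\end{equation}

\paragraph{Step 2: existence of the limits.}
Fix $s>0$ and $x$. Let $\overline v(\xi)$ and $\underline v(\xi)$ be the upper and lower limits of $v(s,x)$ as $\lambda\to\infty$; both are bounded by $(2s)^{-1/2}$. Take a strictly positive $f\in\HH$. Lemma \ref{lem:order} gives
\[
\overline v(\xi)\le\underline v(\xi+af)\qquad\text{for every }a>0.
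\]
By the Cameron--Martin theorem, the mean of the right-hand side tends to $\E\underline v(\xi)$ as $a\downarrow0$. So $\overline v=\underline v$ almost surely. (This argument is reminiscent of the non-fattening of generic level sets in mean curvature flow.)

For $s\ge1$, the bounds of Step 1 and dominated convergence show that $\Sigma_\lambda(s)$ and $\sqrt\lambda\mu(s)=\sum_k\E[v(s,0)\xi(\one_{\square_k})]$ converge as $\lambda\to\infty$. By \eqref{eq:unif}, both $\sqrt\lambda\sigma_\lambda$ and $\sqrt\lambda\sigma_\lambda c_\lambda$ have finite limits. It remains to prove that
\begin{equation}\label{eq:remain}
\sqrt\lambda\,\sigma_\lambda c_\lambda\gtrsim1\qquad\text{and}\qquad\lambda\sigma_\lambda^2(1-c_\lambda^2)\gtrsim1.
\end{equation}

\paragraph{Step 3: the first chaos.}
We first show that $M:=\sqrt\lambda\mu(1)\gtrsim1$. By Lemma \ref{lem:det}(b) and comparison with the solution $(1+2t)^{-1/2}$, there is $R$ such that $v(0,\cdot)\ge1$ on $\BB(0,R)$ implies $v(1,0)\ge1/2$. Let $f$ be the indicator of a ball so large that $\rho*f=1$ on $\BB(0,R)$. Decompose $\xi=\xi^\perp+\eta f$, where $\eta=\xi(f)/\|f\|_\HH^2$ is independent of $\xi^\perp$.

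The function $\Phi(a)=\E[v(1,0)\,|\,\eta=a]$ is odd and non-decreasing. There is $a_0$, independent of $\lambda$, such that $\rho*\xi^\perp+a_0\ge1$ on $\BB(0,R)$ with probability at least $9/10$. Since $v(1,0)\ge-1$ always, we get $\Phi(a_0)\ge1/3$. Therefore
\[
M\ge\E D_fv(1,0)=\|f\|_\HH^2\,\E[\eta\Phi(\eta)]\gtrsim1.
\]

From now on let $f=\one_{\square_0}$ and $\eta=\xi(f)$, and let $\nu$ be the standard Gaussian density. Write $v^a$ for the solution driven by $\xi+(a-\eta)f$. It is independent of $\eta$ and non-decreasing in $a$, and $D_fv=\partial_av^a|_{a=\eta}$. By \eqref{eq:infl},
\begin{equation}\label{eq:tv}
\int_\R\partial_av^a(1,x)\dd a\le g_1(x).
\end{equation}
Using \eqref{eq:infl} and \eqref{eq:mart} again, we get for $r\ge1$
\[
\E[D_fv(1,x)\,v(r,z)^2]\le g_1(x)\,\E\sup_av^a(r,z)^2\lesssim g_1(x)\,r^{-d/2}.
\]
Now, for $t\ge1$,
\[
\sqrt\lambda\mu(t)=\E\int D_fv(t,x)\dd x=\E\int D_fv(1,x)\,\mathbb E_{1,x}\Big[e^{-3\int_1^tv(r,B_r)^2\dd r}\Big]\dd x.
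\]
The measure $D_fv(1,x)\dd x\dd\PP$ has total mass $M$. Jensen's inequality for this measure gives $\sqrt\lambda\mu(t)\ge Me^{-C/M}\gtrsim1$. By \eqref{eq:unif}, the first bound in \eqref{eq:remain} holds, say with constant $c_0>0$.

\paragraph{Step 4: the higher chaoses.}
Let
\[
Y=\sqrt\lambda\,m_*\langle Z,f\rangle=\lim_{t\to\infty}\int D_fv(t,x)\dd x\le\int D_fv(1,x)\dd x.
\]
By \eqref{eq:constants} and stationarity,
\[
\E Y=\sqrt\lambda\sigma_\lambda c_\lambda\ge c_0,\qquad\sum_{n\ge1}\frac{\|\Pi_nY\|_2^2}{n+1}\le\lambda\sigma_\lambda^2(1-c_\lambda^2).
\]
Choose $\psi\in C_c^\infty(\R)$, independent of $\lambda$, such that $\psi\nu$ is a probability density with $\|\psi\nu\|_\infty\int g_1\le c_0/2$. Then $\E\psi(\eta)=1$, and \eqref{eq:tv} gives $\E[Y\psi(\eta)]\le c_0/2$. Applying the Cauchy--Schwarz inequality to the chaos expansions,
\[
\frac{c_0^2}4\le\Cov(Y,\psi(\eta))^2\le\lambda\sigma_\lambda^2(1-c_\lambda^2)\,\E[\psi(\eta)^2+\psi'(\eta)^2].
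\]
This is the second bound in \eqref{eq:remain}. The proof of Theorem \ref{thm:main} is complete.\qed

\subsection{The subcritical and weak coupling regimes}

\begin{proof}[Proof of Proposition \ref{prop:sub}]
By \eqref{eq:ode}, $m(t)^{-2}\gtrsim\lambda t^{1-\alpha/2}$ for $t\ge1$. Taking logarithms, we find
\[
\limsup_{t\to\infty}6\lambda t\,\E[u(t,0)^2]\ge1-\alpha/2>0.
\]
The fields $\hat u_\eps(t,x)=\eps^{-1}u(\eps^{-2}t,\eps^{-1}x)$ solve the equation in \eqref{eq:AC} and are bounded by $(2\lambda t)^{-1/2}$. By interior regularity they are tight for the locally uniform topology. Along a suitable sequence, they therefore converge in law to a continuous symmetric field $\hat u$ with $|\hat u|\le(2\lambda t)^{-1/2}$ and $\E[\hat u(1,0)^2]>0$.

Suppose that deterministic multiples of $\hat u_\eps$ converge in law. The multipliers are bounded along this sequence, so the limit has the law of a multiple of $\hat u$. Its values against test functions are then bounded and symmetric. If they are Gaussian, they vanish.
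\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weak}]
Proposition \ref{prop:W}, with $s=0$ and $\Lambda=1$, gives
\[
\|m(t)^{-1}D_yu(t,x)-h_t(x-y)\|_2\le C\sqrt\lambda\,h_t(x-y).
\]
By \ref{G1}, $\|u(t,x)-m(t)X(t,x)\|_2\le C\sqrt\lambda\,m(t)\|h_t\|_\HH$. Inserting this in \eqref{eq:ode} yields $\bar m^{-2}\le m^{-2}\le(1+C\sqrt\lambda)^2\bar m^{-2}$. The last two estimates give the claim.
\end{proof}

\appendix
\section{Deterministic estimates on the Allen--Cahn equation}

Here $v$ and $v'$ are classical solutions of $\partial_tv=\Delta v-v^3$ on $(0,\infty)\times\R^d$, continuous up to time zero. The first lemma uses the classical barrier of Keller and Osserman.

\begin{lemma}\label{lem:det}
There are $C,c>0$ and $t_0\ge1$, depending only on $d$, such that the following hold.
\begin{enumerate}[label=(\alph*)]
\item $|v(t,x)|\le(2t)^{-1/2}$.
\item If $\theta\ge0$ and $v(0)\le v'(0)+\theta$ on $\BB(x,R)$, then $v(t,x)\le v'(t,x)+\theta+CR^{-1}e^{-cR^2/t}$.
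\item If $v(0)=v'(0)$ outside $\BB(z,R)$, then $|v-v'|(t,x)\le C_R\,p_{t_0t}(x-z)$ for $t\ge1$, where $C_R$ depends only on $d$ and $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K^2=8d+32$ and $\psi(y)=KR/(R^2-|y-x|^2)$. This function blows up at the boundary of $\BB(x,R)$ and satisfies $\Delta\psi\le\psi^3/4$ inside. Hence $(2t)^{-1/2}+\psi$ is a supersolution that is infinite on the parabolic boundary of the cylinder. Comparing it with $\pm v$ and letting $R\to\infty$ gives (a).

The difference $w=v-v'$ solves $\partial_tw=\Delta w-Vw$, where $V=v^2+vv'+v'^2\ge w^2/4$. At a point where $w>\theta+\psi$, we have $(\partial_t-\Delta)(w-\psi)<0$. The maximum principle thus gives $w\le\theta+\psi$ on $\BB(x,R)$ at all times. In particular, $w\le\theta+2K/R$ on the closure of $\BB(x,R/2)$. By the Feynman--Kac formula in this smaller ball, $w(t,x)$ is at most $\theta$ plus $2K/R$ times the probability of leaving the ball before time $t$. This proves (b).

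For (c), we use (b) on $\BB(x,|x-z|/2)$ when $|x-z|\ge2R$, and (a) otherwise. This gives $|w(1,\cdot)|\le C_R\,p_{t_0}(\cdot-z)$ for a suitable $t_0$. Since $V\ge0$, we conclude that $|w(t)|\le p_{t-1}*|w(1)|\le C_R\,t_0^{d/2}\,p_{t_0t}(\cdot-z)$.
\end{proof}

\begin{lemma}\label{lem:order}
Let $g,g'$ be continuous with $g<g'$ everywhere, and let $v_a$ and $v'_b$ be solutions with data $ag$ and $bg'$. Then, for all $t>0$ and $x\in\R^d$,
\[
\limsup_{a\to\infty}v_a(t,x)\le\liminf_{b\to\infty}v'_b(t,x).
\]
\end{lemma}

\begin{proof}
Fix $R,\theta>0$. Since $\max(-g,g')>0$, compactness provides $r,\delta>0$ such that, for each $y\in\BB(x,R)$, either $g'\ge\delta$ on $\BB(y,r)$ or $g\le-\delta$ on $\BB(y,r)$.

In the first case we compare $v'_b$ with a spatially constant solution using Lemma \ref{lem:det}(b), and bound $v_a$ using Lemma \ref{lem:det}(a). This gives
\[
v_a(s,y)-v'_b(s,y)\le(2s)^{-1/2}-\big(2s+(b\delta)^{-2}\big)^{-1/2}+Cr^{-1}e^{-cr^2/s}.
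\]
In the second case the same bound holds with $a$ in place of $b$ on the right. Choosing $s<t$ small, and then $a$ and $b$ large, we get $v_a(s)\le v'_b(s)+\theta$ on $\BB(x,R)$. Lemma \ref{lem:det}(b), applied from time $s$, now gives $v_a(t,x)\le v'_b(t,x)+\theta+C/R$ for all large $a$ and $b$. Since $R$ and $\theta$ are arbitrary, the claim follows.
\end{proof}

\end{document}
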